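\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Ind{\setbox0=\hbox{$x$}\kern\wd0\hbox to 0pt{\hss$\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$\smile$\hss}\kern\wd0}
\def\Notind{\setbox0=\hbox{$x$}\kern\wd0\hbox to 0pt{\mathchardef\nn=12854\hss$\nn$\kern1.4\wd0\hss}\hbox to 0pt{\hss$\mid$\hss}\lower.9\ht0\hbox to 0pt{\hss$\smile$\hss}\kern\wd0}
\newcommand{\ind}{\mathop{\Ind}\nolimits}
\newcommand{\nind}{\mathop{\Notind}\nolimits}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathbb M}
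\newcommand{\hull}[1]{\langle #1\rangle}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\Cb}{Cb}
\DeclareMathOperator{\col}{col}

\title{The stable forking conjecture fails in rank three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Freitag and Mutchnik refuted the stable forking conjecture with a theory of infinite rank. We determine the finite ranks in which it fails: there is a supersimple counterexample between types of $\SU$-ranks $m$ and $n$ exactly when $m,n\geq 3$. The forking relation itself is always stable between types of rank three. It can be unstable in rank four, even in a countably categorical theory.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Kim and Pillay \cite{KP}, forking in a simple theory obeys most of the laws that it obeys in a stable theory. In 1996, Hart, Kim and Pillay proposed an explanation for this (see \cite{Kim}). Recall that a formula $\varphi(x,y)$ is \emph{stable} if there is no sequence $(a_i,b_i)_{i<\omega}$ with $\models\varphi(a_i,b_j)$ exactly when $i<j$.

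\begin{conj}[Stable forking conjecture]
If $a\nind_C b$ in a simple theory, then $\tp(a/Cb)$ contains an instance of a stable formula that forks over $C$.
\end{conj}

We work over $C=\emptyset$; any other base can be named by constants. Say that a dependence $a\nind b$ \emph{has a stable witness} if there is a stable parameter-free formula $\varphi(x,y)$ such that $\models\varphi(a,b)$ and $\varphi(x,b)$ forks over $\emptyset$. Say that \emph{the forking relation is stable} between two types if there is no indiscernible sequence $(a_i,b_i)_{i<\omega}$ of pairs of their realizations with $a_i\nind b_j$ exactly when $i<j$. Such a sequence would give a dependence with no stable witness.

The closest earlier results are the following.
\begin{itemize}
\item Peretz \cite{Peretz} finds stable witnesses between types of $\SU$-rank two in countably categorical supersimple theories, and begins the analysis of rank three.
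\item Brower \cite{Brower} removes countable categoricity, and lets one of the two types have any finite rank.
\item Palac\'in and Wagner \cite{PW} treat countably categorical supersimple CM-trivial theories.
\item Mutchnik \cite{Mutchnik} reduces stability of the forking relation in each finite rank to finitely many pregeometries. He records rank three as open, even under countable categoricity.
\item Freitag and Mutchnik \cite{FM} disprove the conjecture, using a module of infinite rank over a noncommutative division ring. They ask whether there are counterexamples of finite rank, with $\SU(a)=\SU(b)=3$, in a countably categorical theory, or without a group.
\end{itemize}

We answer these four questions. Our main theorem gives the exact range of finite ranks in which the conjecture fails.

\begin{theorem}\label{main}
There is a supersimple theory of finite $\SU$-rank, in a finite language and with no infinite group type-definable in imaginaries, in which for all integers $m,n\geq3$ some dependence $a\nind b$ with $\SU(a)=m$ and $\SU(b)=n$ has no stable witness.
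\end{theorem}

By Brower's theorem, neither bound can be lowered; we include a proof as Proposition \ref{ranktwo}. The example of \cite{FM} works by making the forking relation unstable. This cannot be done in rank three:

\begin{theorem}\label{three}
In every supersimple theory, the forking relation is stable between types of $\SU$-rank at most $3$. If the theory is also countably categorical, every dependence between finite tuples of rank at most $3$ has a stable witness.
\end{theorem}

So stability of the forking relation between two types does not produce stable witnesses. Both assertions of Theorem \ref{three} are sharp, by the case $m=n=4$ of our last theorem.

\begin{theorem}\label{four}
Let $m,n$ be positive integers with $\frac1m+\frac1n\leq\frac12$. There is a countably categorical supersimple theory of finite $\SU$-rank, with no infinite group type-definable in imaginaries, in which the forking relation is unstable between a type of rank $m$ and a type of rank $n$.
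\end{theorem}

\subsection{Motivating examples}

In projective $3$-space over an algebraically closed field, points and planes have rank $3$ and lines have rank $4$. A point $p$ on a line $l$ and a plane $q$ through $l$ are always incident, and hence dependent, even when they are independent over $l$. To make the forking relation unstable, one wants a geometry in which this incidence may either hold or fail. The random graph plays that role for two families of subspaces in \cite{FM}. For Theorem \ref{four} we build such a geometry freely from triangles $p,l,q$. The inequality on $m$ and $n$ is a nonpositive curvature condition. When $m=n=3$, the independence theorem instead recovers enough projective geometry to force the dependence, and this proves Theorem \ref{three}.

Theorem \ref{main} needs another mechanism. Give each line a color from a set of rank one with a successor function $S$, and name one color $\gamma_0$. Elements $p,q$ of rank $3$ joined by a line of color $\gamma$ will have joint rank $5$ over $\gamma$. Thus they are dependent if $\gamma=S^j\gamma_0$, and independent if $\gamma$ is generic. We allow, but do not require, a second line of color $S\gamma$ joining $p$ and $q$. This forces a stable formula that holds for one color to hold for the next, and by compactness for a generic color.

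\subsection{Sources of the methods}

Both examples are Hrushovski constructions. The use of an exponential size bound to obtain the independence theorem is due to Hrushovski \cite{Hr}; see also \cite{Evans}. The usual constructions of this kind satisfy stable forking \cite{Pour}. Our predimension also counts two-dimensional cells, and we prove submodularity only on convex sets. M\"uller and Tent \cite{MT} earlier used a predimension that is not submodular to build point-line-plane geometries. Lemma \ref{collapse} is a weight argument in the style of \cite{Gersten,Wise}. The second step of Proposition \ref{rigid} adapts the Ingleton--Main lemma \cite{IM}.

\subsection{Organization}

Section \ref{prelim} introduces the predimension and proves its submodularity. Section \ref{theories} constructs the theories and describes their types. Section \ref{false} proves that they are simple and verifies that they are counterexamples; a sidebar shows that they have no groups. Section \ref{low}, which is independent of Sections \ref{prelim}--\ref{false}, treats ranks two and three in arbitrary supersimple theories.

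\section{Combinatorial preliminaries}\label{prelim}

\subsection{Complexes and convex sets}

We treat two cases together. In each, a structure includes a graph whose vertices fall into sorts $P,Q,L$, with no edge inside a sort. Elements of $L$ are called \emph{lines}.
\begin{itemize}
\item In the \emph{triangular case}, we fix $m,n$ with $\frac1m+\frac1n\le\frac12$. The \emph{faces} are the triangles of the graph.
\item In the \emph{square case}, there are no edges between $P$ and $Q$, and the \emph{faces} are the $4$-cycles. There is also a sort $\Gamma$ of \emph{colors}, which are not vertices. It comes with a map $\col:L\to\Gamma$ and a permutation $S$ with no finite orbit, regarded as a binary relation.
\end{itemize}
Statements about colors are vacuous in the triangular case. A \emph{cell} is a vertex, edge or face. The \emph{link} of a vertex $v$ is the graph on the neighbors of $v$ in which $u,u'$ are joined when the edges $vu,vu'$ lie on a common face. Assign weights $w$ and numbers $g$ as follows:
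\[
\begin{array}{l|ccc|ccc|ccc}
 & w(P)&w(Q)&w(L)&w(PL)&w(QL)&w(PQ)&g(P)&g(Q)&g(L)\\ \hline
\text{triangular}&m-1&n-1&m+n-3&m-2&n-2&0&n&m&2\\
\text{square}&2&2&2&1&1&&2&2&2
\end{array}
\]
For a finite set $X$, let $|X|$ be its number of vertices, and $\|X\|$ its \emph{size}, counting colors as well. Let $\eps(X)$ be the total weight of its vertices minus the total weight of its edges. If $N$ is a finite set of vertices disjoint from $A$, let $\eps(N/A)$ be $\eps(N)$ minus the total weight of the edges from $N$ to $A$.

\begin{definition}
A \emph{complex} is a structure satisfying the following.
\begin{itemize}
\item[(K1)] In the triangular case, the link of each $v$ has no cycle of length less than $2g(v)$. In the square case, each face consists of a vertex in $P$, a vertex in $Q$, and two lines with colors of the form $\gamma,S\gamma$.
\item[(K2)] $|X|\le 3^{\eps(X)-2}$ for every finite $X$.
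\end{itemize}
A subset $A$ is \emph{convex} if it contains the colors of its lines and $\eps(N/A)>0$ for every finite nonempty set $N$ of vertices outside $A$.
\end{definition}

In the square case, (K1) implies that two vertices have at most two common neighbors. So in both cases two adjacent edges lie on at most one face, and the link of $v$ is bipartite of girth at least $2g(v)$. A convex set containing three vertices of a face contains the face.

The empty set is convex by (K2). For $A\subseteq B$ we have $\eps(N/A)\ge\eps(N\cap B/A)+\eps(N\setminus B/B)$. Hence a convex subset of a convex set is convex, and the intersection of two convex sets is convex.

The function $\eps$ is submodular. So, by (K2), among the finite vertex sets containing the vertices of a finite set $X$ there is a largest one minimizing $\eps$. Adding the colors of its lines and the colors in $X$ gives the least convex set $\hull X$ containing $X$. By the minimality of $\eps$,
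\begin{equation}\label{hull}
\eps(N/\hull X\setminus N)\le0\quad\text{for every set of vertices }N\subseteq\hull X\setminus X.
\end{equation}
By (K2), the size of $\hull X$ is bounded in terms of the size of $X$. Thus convexity of a finite tuple is a first-order property, and $\hull X\subseteq\acl(X)$.

For $v\in A$, an \emph{$A$-arc} at $v$ is a path of length at least $2$ in the link of $v$ whose ends lie in $A$ and whose interior vertices do not.

\begin{lemma}\label{arc}
If $A$ is convex, every $A$-arc at $v$ has length at least $g(v)$. If we only assume that $\eps(N/A)\ge0$ for all $N$, it has length at least $g(v)-1$.
\end{lemma}

\begin{proof}
There is nothing to prove when $g(v)=2$. By symmetry, assume we are in the triangular case and $v\in P$. The weight of a neighbor of $v$, less the weight of its edge to $v$, is $n-1$. An edge of the link has weight $n-2$. So the interior $N$ of an arc of length $r$ satisfies $\eps(N/A)\le(r-1)(n-1)-r(n-2)=r-n+1$.
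\end{proof}

\subsection{The predimension}

For finite $X$, let $\chi(X)$ be its number of vertices, minus its number of edges, plus its number of faces. A \emph{run} of $X$ is a maximal subset of the form $\{\gamma,S\gamma,\dots,S^k\gamma\}$. The number $\rho(X)$ of runs is the number of colors in $X$ minus the number of pairs $\{\gamma,S\gamma\}\subseteq X$. For finite convex $X$, define
\[
\delta(X)=\eps(X)+\chi(X)+\rho(X).
\]

\begin{lemma}\label{collapse}
Let $X,Y$ be finite convex subsets of a complex, and let $W\supseteq X\cup Y$ be finite. Suppose the graph on $W$ has $c$ connected components disjoint from $X\cup Y$. Then
\[
\chi(W)\le\chi(X)+\chi(Y)-\chi(X\cap Y)+c.
\]
\end{lemma}

\begin{proof}
For a cell $z$, let $t(z)\in\{0,1,2\}$ count how many of $X,Y$ fail to contain $z$. Call $z$ \emph{new} if $t(z)=2$. We claim that for each finite nonempty set $\mathcal F$ of new faces, some new edge lies on exactly one member of $\mathcal F$.

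Suppose not, and let $\Sigma$ consist of the faces in $\mathcal F$ with their edges and vertices. Apply the convexity of $X$ to the vertices of $\Sigma$ outside $X$, do the same for $Y$, and add. This gives
\begin{equation}\label{positive}
\sum_{v\in\Sigma}t(v)w(v)>\sum_{e\in\Sigma}t(e)w(e),
\end{equation}
where $v$ ranges over vertices and $e$ over edges.

Divide the weight of each edge $e$ into nonnegative shares $w(e,v)$ for its two ends. In the square case, divide it equally. In the triangular case, give $(m-1)/n$ to the $P$-end of a $PL$-edge, $(n-1)/m$ to the $Q$-end of a $QL$-edge, and the remainders to the lines. If $e,e'$ are the two edges of a face at $v$, then $\theta(v)=w(e,v)+w(e',v)$ depends only on the sort of $v$, and
\[
g(v)\theta(v)\ge w(v).
\]
This is an equality except possibly for a line in the triangular case, where the left side minus the right side is $(m+n-1)(1-\frac2m-\frac2n)\ge0$.

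To contradict \eqref{positive}, we show for each vertex $v$ of $\Sigma$ that
\[
\sum_{e\in\Sigma,\ v\in e}t(e)w(e,v)\ge t(v)w(v).
\]
This is clear if $t(v)=0$. Otherwise consider the link of $v$ in $\Sigma$. Suppose it contains a cycle, of length $r\ge2g(v)$. The corresponding edges $e$ at $v$ have $t(e)\ge t(v)$, and their shares add up to $r\theta(v)/2\ge w(v)$, as required. If $t(v)=2$, every edge at $v$ is new, so the link has minimum degree at least $2$ and does contain a cycle.

Finally let $t(v)=1$, say $v\in X\setminus Y$, and suppose the link has no cycle. It has a vertex outside $X$, since no face in $\mathcal F$ lies in $X$. Every such vertex has degree at least $2$, since its edge to $v$ is new. So the link contains an $X$-arc, of length $r\ge g(v)$. We have $t(e)=1$ at its ends and $t(e)=2$ in its interior, so it contributes $r\theta(v)\ge w(v)$. This proves the claim.

By the claim, we can delete the new faces of $W$ one at a time, each together with a new edge lying on no other remaining face. This changes neither the Euler characteristic nor the components. The number of new vertices is then at most $c$ plus the number of remaining new edges. The cells that are not new contribute $\chi(X)+\chi(Y)-\chi(X\cap Y)$.
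\end{proof}

\begin{prop}\label{submod}
If $X,Y$ are finite convex subsets of a complex and $W=\hull{X\cup Y}$, then
\[
\delta(X)+\delta(Y)-\delta(X\cap Y)-\delta(W)\ \ge\ \eps(X)+\eps(Y)-\eps(X\cap Y)-\eps(W)\ \ge\ 0.
\]
\end{prop}

\begin{proof}
The second inequality follows from
\begin{equation}\label{epssub}
\eps(W)\le\eps(X\cup Y)\le\eps(X)+\eps(Y)-\eps(X\cap Y).
\end{equation}
Put $\chi_0=\chi(X)+\chi(Y)-\chi(X\cap Y)$. By \eqref{hull} and (K2), every component of $W$ meets $X\cup Y$. So $\chi(W)\le\chi_0$, which finishes the triangular case.

In the square case, partition the lines of $W$ into \emph{clusters} by the equivalence relation generated by lying on a common face of $W$. Let $D_1,\dots,D_k$ be the clusters disjoint from $X\cup Y$. The colors of a cluster are consecutive, so
\[
\rho(W)\le\rho(X\cup Y)+k\le\rho(X)+\rho(Y)-\rho(X\cap Y)+k.
\]
It therefore suffices to show that $\chi(W)+k\le\chi_0$.

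Let $D_i$ have $t_i$ neighbors in $W$, and let $\Sigma_i$ be $D_i$ together with these neighbors. As $\Sigma_i$ is connected, Lemma \ref{collapse} applied with two empty sets gives $\chi(\Sigma_i)\le1$. By \eqref{hull}, each line in $D_i$ has at least two neighbors in $W$, so $|\Sigma_i|\ge3$. Hence $\eps(\Sigma_i)\ge4$: three vertices span at most two edges, and (K2) covers larger sets.

Let $W^\circ=W\setminus\bigcup D_i$, and suppose it has $c$ components disjoint from $X\cup Y$. These contain no lines, so they are single vertices. Apply \eqref{hull} to these $c$ vertices together with $\bigcup D_i$:
\[
0\ge 2c+\sum_i(\eps(\Sigma_i)-2t_i)\ge2\Big(c+\sum_i(2-t_i)\Big).
\]
By Lemma \ref{collapse} for $W^\circ$, we conclude that
\[
\chi(W)+k=\chi(W^\circ)+\sum_i(\chi(\Sigma_i)-t_i+1)\le\chi_0+c+\sum_i(2-t_i)\le\chi_0.\qedhere
\]
\end{proof}

\section{The theories $T^{\square}$ and $T^{m,n}$}\label{theories}

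Let $\K$ be the elementary class of complexes, possibly empty or infinite, such that
\begin{itemize}
\item[(K3)] every finite nonempty convex $X$ satisfies $\delta(X)>0$ and $|X|\le3^{\delta(X)}\|X\|^{1/2}$.
\end{itemize}
In the triangular case the bound just says $|X|\le9^{\delta(X)}$. In the square case it relaxes slowly as colors are added. This slack is used in Proposition \ref{embedding}, and it keeps the theory from detecting that two distant colors lie in one orbit.

A subset $A$ of a complex $U$ is \emph{closed}, written $A\le U$, if it is convex and $\delta(X)>\delta(X\cap A)$ for every finite convex $X\not\subseteq A$. This relation is transitive. The colors of a closed set form a union of orbits, since $\delta(\{\gamma,S\gamma\})=\delta(\{\gamma\})=\delta(\{S\gamma\})$. So closed subsets of members of $\K$ are in $\K$.

For finite $X\subseteq U\in\K$ and any $B\subseteq U$, put
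\begin{gather*}
d(X)=\min\{\delta(W):W\supseteq X\text{ finite and convex}\},\\
d(X/B)=\min\{d(XB_0)-d(B_0):B_0\subseteq B\text{ finite}\},\qquad \cl(B)=\{v:d(v/B)=0\}.
\end{gather*}
By Proposition \ref{submod}, $d$ is monotone and submodular. As usual, it follows that $d(XY/B)=d(X/YB)+d(Y/B)$ and that $\cl$ is a closure operator. The value of $d$ is the same in $U$ and in a closed subset of $U$. Write $A\ind^d_CB$ if $d(X/BC)=d(X/C)$ for all finite $X\subseteq A$.

Call a finite convex set $E$ \emph{tight} if $\delta(E)=d(E)$. By submodularity,
\begin{equation}\label{tight}
\delta(Y)\ge\delta(Y\cap E)\quad\text{for tight $E$ and finite convex $Y$.}
\end{equation}
Every finite $X$ has a \emph{tight hull}, by which we mean a convex $E\supseteq X$ with $\delta(E)=d(X)$. It lies in $\cl(X)$ and in every closed set containing $X$. If $E$ is tight and $A$ is closed, then $E\cap A$ is tight, by \eqref{tight} applied to a tight hull of $E\cap A$.

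\begin{lemma}\label{closure}
In $U\in\K$, the set $\cl(B)$ is the least closed set containing $B$. For closed $A$ and finite $X$,
\begin{equation}\label{relative}
d(X/A)=\min\{\delta(W)-\delta(W\cap A):W\supseteq X\text{ finite and convex}\}.
\end{equation}
\end{lemma}

\begin{proof}
Given $W$, let $E$ be a tight hull of $W\cap A$. Then $d(X/A)\le\delta(\hull{W\cup E})-\delta(E)\le\delta(W)-\delta(W\cap A)$. Equality holds when $W$ is a tight hull of $XC$, for a finite $C\subseteq A$ with $d(X/C)=d(X/A)$. This proves \eqref{relative}, which shows that $\cl(A)=A$ for closed $A$.

Now let $A=\cl(B)$. It is a directed union of tight sets, so it is convex. Suppose $Y$ is finite and convex with $\delta(Y)\le\delta(Y\cap A)$, and let $E$ be a tight hull of $Y\cap A$. Then $\delta(\hull{E\cup Y})\le\delta(E)$, so $Y\subseteq A$.
\end{proof}

For finite convex sets $X\subsetneq Y$, call $Y$ a \emph{minimal extension} of $X$ if $\delta(Y)\le\delta(X)$, while $\delta(Y')>\delta(X)$ for every convex $Y'$ strictly between them.

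\begin{lemma}\label{minimal}
Let $U\in\K$. A convex set is closed if and only if it contains all minimal extensions of its finite convex subsets. A finite convex set has only finitely many minimal extensions of each size. Consequently $\cl(B)\subseteq\acl(B)$.
\end{lemma}

\begin{proof}
If $Y$ is a minimal extension of a subset of a convex set $A$, then $\delta(Y)\le\delta(Y\cap A)$. Conversely, a smallest convex $Y\not\subseteq A$ with $\delta(Y)\le\delta(Y\cap A)$ is a minimal extension of $Y\cap A$. This gives the first assertion.

Let $Y_1,\dots,Y_k$ be minimal extensions of $X$ of size at most $s$, each containing a vertex not in the earlier ones. Let $W=\hull{\bigcup Y_i}$. Adding the $Y_i$ one at a time, submodularity gives $\delta(W)\le\delta(X)$. Also $k\le|W|$ and $\|W\|\le2|W|+ks\le(s+2)|W|$. By (K3), $k\le9^{\delta(X)}(s+2)$. So only finitely many vertices occur in such extensions.

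Each run of a minimal extension $Y$ meets $X$ or contains the color of a line of $Y$, since otherwise deleting it would lower $\delta$. So only finitely many colors occur as well.
\end{proof}

We turn to amalgamation. Suppose three structures $A_{12},A_{13},A_{23}$, the \emph{factors}, agree on their overlaps. Write $A_i$ for the intersection of the two factors with index $i$, and $A_0$ for the intersection of all three. Let $U$ be their union, with no further edges. For $W\subseteq U$ write $W_{ij}=W\cap A_{ij}$ and $W_i=W\cap A_i$. Taking $A_{23}=A_{12}\cap A_{13}$ gives the union of two structures as a special case.

\begin{lemma}\label{glue}
Suppose each factor $A_{ij}$ is a convex subset of a complex, and that within $A_{ij}$:
\begin{itemize}
\item $A_i$ and $A_j$ are convex;
\item no edge of positive weight joins $A_i\setminus A_0$ to $A_j\setminus A_0$;
\item $\eps(N/A_i\cup A_j)\ge0$ for all $N$.
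\end{itemize}
Then each factor is convex in $U$, each face of $U$ lies in a factor, and $U$ satisfies \textup{(K1)} and \textup{(K2)}.
\end{lemma}

\begin{proof}
Let $N$ be a finite nonempty set of vertices outside $A_{12}$. If $N_3\ne\emptyset$, then
\[
\eps(N/A_{12})\ge\eps(N_3/A_0)+\eps(N_{13}\setminus N_3/A_1\cup A_3)+\eps(N_{23}\setminus N_3/A_2\cup A_3)>0.
\]
Otherwise $\eps(N/A_{12})=\eps(N_{13}/A_1)+\eps(N_{23}/A_2)>0$. So the factors are convex. If a finite set $X$ of vertices lies in no factor, then $\eps(X_{ij})\le\eps(X)-1$ for all $ij$. Thus $|X|\le\sum|X_{ij}|\le3^{\eps(X)-2}$, proving (K2).

Two edges of any $4$-cycle lie in one factor, which then contains the cycle by convexity. A triangle lying in no factor would have a vertex in each $A_i\setminus A_0$, which the second hypothesis forbids. So faces lie in factors, and (K1) follows in the square case.

In the triangular case, let $C$ be a cycle in the link of $v\in P\cup Q$ such that $C\cup\{v\}$ lies in no factor. The edges of $C$ have positive weight. We apply Lemma \ref{arc} in three cases.

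If $v\notin A_0$, then $v$ lies in exactly two factors, say $v\in A_1$. The cycle lies in $A_{12}\cup A_{13}$ and meets both $A_{12}\setminus A_1$ and $A_{13}\setminus A_1$. So it contains two edge-disjoint $A_1$-arcs, and has length at least $2g(v)$.

If $v\in A_0$ and $C\subseteq A_1\cup A_2\cup A_3$, then $C$ meets each $A_i\setminus A_0$. So it contains two edge-disjoint $A_0$-arcs, with the same conclusion.

Otherwise $v\in A_0$ and, say, $C$ meets $A_{12}\setminus(A_1\cup A_2)$. Then it contains an $(A_1\cup A_2)$-arc inside $A_{12}$, and also an $A_{12}$-arc. Its length is at least $2g(v)-1$, and is even.
\end{proof}

\begin{prop}\label{amalgam}
Suppose that each $A_{ij}$ is in $\K$, and that $A_i,A_j\le A_{ij}$ and $A_i\ind^d_{A_0}A_j$ in $A_{ij}$. Then $U\in\K$, each factor is closed in $U$, and $A_{13}\ind^d_{A_1}A_{12}$ in $U$.
\end{prop}

\begin{proof}
We first check that Lemma \ref{glue} applies. Take finite $F_i\subseteq A_i$ and $F_j\subseteq A_j$. For a large enough finite $C\subseteq A_0$ we have $d(F_iF_jC)+d(C)=d(F_iC)+d(F_jC)$. Tight hulls $E_i,E_j$ of $F_iC,F_jC$ then satisfy
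\[
\delta(\hull{E_i\cup E_j})+\delta(E_i\cap E_j)\ge\delta(E_i)+\delta(E_j).
\]
By Proposition \ref{submod}, both inequalities in \eqref{epssub} are equalities for $E_i,E_j$. As $F_i,F_j$ were arbitrary, this gives the last two hypotheses of the lemma.

So $U$ is a complex, and Proposition \ref{submod} holds in $U$. Each cell and each pair $\{\gamma,S\gamma\}$ lies in a factor. By inclusion-exclusion, every finite convex $V\subseteq U$ satisfies
\begin{equation}\label{cyclic}
\delta(V)=[\delta(V_{13})-\delta(V_1)]+[\delta(V_{12})-\delta(V_2)]+[\delta(V_{23})-\delta(V_3)]+\delta(V_0).
\end{equation}

Fix a finite convex $W$; for now, $d$ is computed in the factors. Choose finite $F_2\subseteq A_2$ and $F_0\subseteq A_0$ with $d(W_{12}/F_2)=d(W_{12}/A_2)$ and $d(F_2/F_0)=d(F_2/A_0)$. By independence, the last number equals $d(F_2/A_3)$. So a tight hull $E$ of $W_{12}F_2F_0$ in $A_{12}$ satisfies
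\[
\delta(E)\le d(W_{12}/A_2)+d(F_2/A_3)+d(F_0).
\]
Put $V=\hull{W\cup E}$. Applying \eqref{relative} to the brackets in \eqref{cyclic} gives $\delta(V)\ge d(W_{13}/A_1)+\delta(E)$. Since $W\cap E=W_{12}$, submodularity yields
\begin{equation}\label{gain}
\delta(W)-\delta(W_{12})\ge d(W_{13}/A_1).
\end{equation}
Symmetrically, the left side is at least $d(W_{23}/A_2)$. It is therefore positive unless $W\subseteq A_{12}$. So $A_{12}\le U$, and likewise for the other factors.

If $W$ lies in no factor, then $0\le\delta(W_{ij})\le\delta(W)-1$ for all $ij$, and summing the bounds on the $|W_{ij}|$ gives (K3) for $W$. Thus $U\in\K$. The independence follows from \eqref{gain} and \eqref{relative}.
\end{proof}

The class $\K$ is closed under unions of $\le$-chains, and closures of countable sets are countable. By amalgamation and the usual chain argument, there is $M\in\K$ with the following property: whenever $A\le M$ and $A\le B\in\K$ with $B$ countable, $B$ embeds in $M$ over $A$ with closed image. The theory of $M$ is denoted $T^{\square}$ in the square case and $T^{m,n}$ in the triangular case. Let $\M\in\K$ be a monster model of this theory. Closures of finite sets may be infinite in the square case, so some care is needed to transfer the embedding property to $\M$.

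\begin{prop}\label{embedding}
If $A\le\M$ and $A\le B\in\K$ with $B$ small, then $B$ embeds in $\M$ over $A$ with closed image.
\end{prop}

\begin{proof}
Fix a finite convex $X_0\subseteq B$ and $s<\omega$. In any complex containing a convex copy of $X_0$, call a set \emph{relevant} if it is a minimal extension, of size at most $s$, of a convex subset of that copy. Choose a tight $D\subseteq B$ containing $X_0$ and the finitely many relevant subsets of $B$. Then $C=D\cap A$ is tight. It suffices to prove:
\begin{itemize}
\item[$(*)$] there is a convex copy of $D$ over $C$ that contains all relevant sets.
\end{itemize}
Indeed, suppose $(*)$ holds in $\M$ for all $X_0$ and $s$. By compactness there is an embedding of $B$ over $A$ that preserves convexity of finite sets, and under which they acquire no further minimal extensions. Its image is closed by Lemma \ref{minimal}.

Let $D^+\subseteq B$ be $D$ together with the orbits of the colors in $D\setminus A$. Given $M'\in\K$ with a convex copy of $C$, let $D*M'$ be the union of $D^+$ and $M'$ over $C$. By Lemma \ref{glue} it is a complex, and its finite convex subsets satisfy
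\begin{equation}\label{twofold}
\delta(Y)=\delta(Y\cap D^+)+\delta(Y\cap M')-\delta(Y\cap C).
\end{equation}
Since $A\le B$, this gives $M'\le D*M'$. Call the copy of $C$ \emph{good} if $D*M'\in\K$ and all relevant subsets of $D*M'$ lie in $D$.

\emph{Goodness is first-order.} Only the size bound in (K3) can prevent $D*M'\in\K$. If $Y$ violates it, then $Y\not\subseteq M'$, and
\[
3^{\delta(Y)}\|Y\|^{1/2}<|Y|\le|D|+3^{\delta(Y)-1}\|Y\|^{1/2}.
\]
Hence $\|Y\|<|D|^2$. So goodness concerns only convex sets $Y$ of bounded size. For these, $Y\cap D^+$ has finitely many possible isomorphism types over $D$. Thus goodness is expressed by a formula in $M'$.

\emph{Good copies in $M$ satisfy $(*)$.} Let $\bar C$ be the closure of $C$ in $M$. By \eqref{twofold}, $\bar C\le D^+\cup\bar C\le D*M$. Embed $D^+\cup\bar C$ in $M$ over $\bar C$ with closed image. The relevant subsets of $M$ lie in this image, and hence in the image of $D$.

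As $(*)$ is first-order in $C$, it remains to show that $C$ is good in $\M$. Let $U\in\K$ be the union of $B$ and $\M$ over $A$, given by Proposition \ref{amalgam}. For finite convex $Y\subseteq D*\M$, both $Y\cap D^+$ and $Y\cap\M$ are convex in $U$. By \eqref{twofold} and submodularity, the convex hull $\hat Y$ of $Y$ in $U$ satisfies $\delta(\hat Y)\le\delta(Y)$. We obtain $\hat Y$ from $Y$ by adding vertices, each with at most one color, and such a step cannot decrease $|Y|^2/\|Y\|$. So (K3) for $\hat Y$ implies (K3) for $Y$.

Finally, let $Y\subseteq D*\M$ be relevant, say a minimal extension of $X\subseteq X_0$. Since $C$ is tight, \eqref{tight} and \eqref{twofold} give $\delta(Y\cap D^+)\le\delta(Y)$. So either $Y\subseteq D^+$ or $Y\cap D^+=X$. In the first case $Y$ is relevant in $B$, so $Y\subseteq D$. In the second case, $X\cup Y'$ is convex for every convex $Y'$ between $X\cap A$ and $Y\cap\M$. By \eqref{twofold}, $Y\cap\M$ is then a minimal extension of $X\cap A$. It lies in $A$ because $A\le\M$, so it is relevant in $B$. Again $Y\subseteq D$.
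\end{proof}

By back-and-forth, we obtain a description of types.

\begin{cor}\label{types}
Every isomorphism between small closed subsets of $\M$ is elementary.
\end{cor}

\section{Failure of stable forking in finite rank}\label{false}

\subsection{Independence and simplicity}

\begin{fact}[{\cite[Theorem 4.2]{KP}}]
Suppose an automorphism-invariant ternary relation on small sets satisfies symmetry, monotonicity, base monotonicity, transitivity, finite character, local character, extension, and the independence theorem over models. Then the theory is simple, and the relation is forking independence.
\end{fact}

The \emph{independence theorem over $C$} is the following statement. If $b_1\ind_Cb_2$, $a_i\ind_Cb_i$ for $i=1,2$, and $a_1\equiv_Ca_2$, then there is $a\ind_Cb_1b_2$ with $a\equiv_{Cb_i}a_i$ for $i=1,2$.

\begin{prop}\label{simple}
The theories $T^\square$ and $T^{m,n}$ are supersimple of finite $\SU$-rank. Forking independence is $\ind^d$, we have $\SU(a/C)\le d(a/C)$ and $\acl=\cl$, and the independence theorem holds over closed sets. Moreover, $T^{m,n}$ is countably categorical.
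\end{prop}

\begin{proof}
The function $d$ is invariant, monotone and submodular, with values in $\omega$. This gives all the axioms except extension and the independence theorem, and it gives local character over finite sets. For extension, apply Proposition \ref{amalgam} to two structures, then Proposition \ref{embedding} and Corollary \ref{types}.

For the independence theorem over a closed set $A_0$, put $A_i=\cl(A_0b_i)$ for $i=1,2$, and $A_{12}=\cl(A_0b_1b_2)$. Take abstract copies $A_{i3}$ of $\cl(A_0b_ia_i)$ over $A_i$. Using $a_1\equiv_{A_0}a_2$, identify the copies of $\cl(A_0a_1)$ and $\cl(A_0a_2)$ as one set $A_3$. Closed sets independent over $A_0$ meet in $A_0$, so Proposition \ref{amalgam} applies. Embed the union in $\M$ over $A_{12}$ with closed image. The common image of $a_1$ and $a_2$ is as required. Models are closed by Lemma \ref{minimal}, so the Kim--Pillay theorem applies.

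Forking lowers $d$, so $\SU\le d$. An element outside $\cl(C)$ forks with itself over $C$, so it is not algebraic over $C$. Since convex hulls have bounded size, $d(X)$ is bounded in terms of $\|X\|$. In the triangular case, (K3) gives $|\cl(X)|\le9^{d(X)}$. By Corollary \ref{types}, there are then finitely many types in each finite tuple of variables.
\end{proof}

We will often use the following standard iteration of the independence theorem. To prove it, choose the $a_j$ in order, amalgamating the prescribed types of $a_j$ over $a_0,\dots,a_{j-1}$ one at a time.

\begin{fact}\label{pairs}
In a simple theory, suppose the independence theorem holds over $C$. Let $p_i\in S(C)$ for $i<k\le\omega$. For some pairs $i<j$, let $p_{ij}\in S(C)$ be the type of a $C$-independent pair of realizations of $p_i$ and $p_j$. Then there is a $C$-independent sequence $(a_i)_{i<k}$ with $a_i\models p_i$, and with $a_ia_j\models p_{ij}$ for all these pairs.
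\end{fact}

In particular, suppose that the independence theorem holds over $C$ and that
\begin{equation}\label{linked}
a\equiv_Ca',\qquad b\equiv_Cb',\qquad a\ind_Cb,\qquad a'\ind_Cb'.
\end{equation}
Then there is an indiscernible sequence $(a_i,b_i)_{i<\omega}$ with $a_ib_j\equiv_C ab$ for $i<j$ and $a_ib_j\equiv_C a'b'$ for $i\ge j$. So $ab$ and $a'b'$ satisfy the same stable formulas $\varphi(x,y)$ over $C$.

\subsection{A dependence with no stable witness in $T^\square$}

We prove Theorem \ref{main}, leaving the assertion about groups to the sidebar. The theory is $T^\square$ with a constant for a color $\gamma_0$ whose orbit $\Gamma_0$ is closed in $\M$. Such a color exists by Proposition \ref{embedding}.

Fix $m,n\ge3$. Let $\Delta$ consist of $\Gamma_0$ and $m+n-6$ further orbits, with representatives $e_1,\dots,e_{m-3}$ and $f_1,\dots,f_{n-3}$. For $j<\omega$, define two structures with color set $\Delta$.
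\begin{itemize}
\item $B_j$ is a path $p,l,q$, where $p\in P$, $q\in Q$ and $\col(l)=S^j\gamma_0$.
\item $B_j^+$ is a $4$-cycle $p,l,q,l'$, where in addition $\col(l')=S^{j+1}\gamma_0$.
\end{itemize}
In either structure, the graph of a nonempty convex set of vertices is a single vertex, an edge, or the whole graph. On these, $\eps$ takes the values $2,3,4$, and $\eps+\chi$ takes the values $3,4,5$. So both structures are in $\K$, and every convex subset whose colors form a union of orbits is closed.

Embed these structures in $\M$ over $\Gamma_0$ with closed images, and put $a=p\bar e$ and $b=q\bar f$. Let $r_j$ and $r_j^+$ be the resulting types of $ab$ over $\gamma_0$. By Corollary \ref{types}, they all have the same restriction to $b$. In each of them,
\[
d(a/\gamma_0)=m,\qquad d(b/\gamma_0)=n,\qquad d(ab/\gamma_0)=m+n-1,
\]
so $a\nind_{\gamma_0}b$. Let $\varphi(x,y)\in r_0$ be a stable formula over $\gamma_0$. We show that $\varphi(x,b)$ does not fork over $\gamma_0$.

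First, $\varphi$ belongs to every $r_j$. Indeed, embed $B_j$ and $B_j^+$ with closed images over their common closed subset $C=\Gamma_0\cup\{l\}$. The type of $a$ over $C$ is the same in both, and so is that of $b$. In both, $d(a/C)=m-2$, $d(b/C)=n-2$ and $d(ab/C)=m+n-4$. So \eqref{linked} holds, and $r_j$ and $r_j^+$ agree on $\varphi$. The same argument over $\Gamma_0\cup\{l'\}$ shows that $r_j^+$ and $r_{j+1}$ agree on $\varphi$.

Now let $a^*l^*b^*$ realize the limit, along a nonprincipal ultrafilter, of the types over $\gamma_0$ of the tuples $alb$ in $B_j$. Then $\models\varphi(a^*,b^*)$ and $b^*\equiv_{\gamma_0}b$. The colors $\gamma_0,\bar e^*,\bar f^*,\col(l^*)$ lie in distinct orbits. Let $B^*$ consist of these orbits and the path $p^*,l^*,q^*$. It is convex, since convexity of finite sets is first-order.

We check that $B^*$ is closed. Let $Y$ be a minimal extension of a finite convex $X\subseteq B^*$. Each element of $X$ is obtained from $\gamma_0a^*l^*b^*$ by applying $\col$ and $S^{\pm1}$ finitely often. So there is a formula in these variables saying that $X$ has a minimal extension of size $\|Y\|$ with a vertex off the path. This formula fails for every $B_j$, as $B_j$ is closed. Hence all vertices of $Y$ lie in $B^*$. Each run of $Y$ meets $X$ or contains the color of a line of $Y$, so $Y\subseteq B^*$.

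We may therefore compute $d$ in $B^*$. A convex set containing $p^*$ and $q^*$ contains $l^*$ and its color, which now contributes a run outside $\Gamma_0$. Thus
\[
d(a^*b^*/\gamma_0)=5+1+(m-3)+(n-3)=m+n=d(a^*/\gamma_0)+d(b^*/\gamma_0).
\]
So $a^*\ind_{\gamma_0}b^*$, and $\varphi(x,b)$ does not fork over $\gamma_0$.

It remains to compute the ranks. When $m=n=3$, we have shown that $p\nind_{\gamma_0}q$ has no stable witness. By Proposition \ref{ranktwo} below and $\SU\le d$, both $p$ and $q$ have rank exactly $3$ over $\gamma_0$. Each $e_i$ and $f_i$ has rank $1$, and the entries of $a$ are independent over $\gamma_0$, as are those of $b$. So $\SU(a/\gamma_0)=m$ and $\SU(b/\gamma_0)=n$. \qed

\subsection{Instability of the forking relation in $T^{m,n}$}

We prove Theorem \ref{four}, again apart from the assertion about groups. Consider a path $p,l,q$ with $p\in P$ and $q\in Q$, and the triangle obtained by adding the edge $pq$. In both, all subsets are convex, and
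\[
\delta(p)=m,\quad\delta(q)=n,\quad\delta(l)=m+n-2,\quad\delta(pl)=\delta(ql)=m+n-1,\quad\delta(plq)=m+n.
\]
The value $\delta(pq)$ is $m+n$ in the path and $m+n-1$ in the triangle. Both structures are in $\K$, and their singletons and the sets $\{p,l\},\{q,l\}$ are closed.

Embed both in $\M$ with closed images and a common line $l$. The two pairs $pq$ satisfy \eqref{linked} over $l$. In the path $p\ind q$, and in the triangle $p\nind q$. So the forking relation is unstable between $\tp(p)$ and $\tp(q)$.

We have $\SU(p)\le m$. The star with center $p$ and leaves $q_1,\dots,q_m\in Q$ is in $\K$, and $\{p\}$ is closed in it. For $i\le m$, it satisfies $d(q_1\dots q_i)=in$ and $d(pq_1\dots q_i)=m+i(n-1)$, so $d(p/q_1\dots q_i)=m-i$. This is a forking chain of length $m$. Hence $\SU(p)=m$, and symmetrically $\SU(q)=n$. \qed

\subsection*{Sidebar: the absence of groups}

The next proposition completes Theorems \ref{main} and \ref{four}.

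\begin{prop}
In $T^\square$ and $T^{m,n}$, every imaginary is interalgebraic with a set of real elements, and no infinite group is type-definable in imaginaries.
\end{prop}

\begin{proof}
Let $e\in\dcl^{eq}(a)$ with $a$ a finite real tuple, and let $C$ be the set of real elements of $\acl^{eq}(e)$. Choose $b\equiv_{Ce}a$ with $b\ind_ea$. Then $\cl(Ca)\cap\cl(Cb)=C$.

Starting with $a_0a_1=ab$, we choose tuples with $a_ia_{i+1}\equiv_Cab$. Write $E_i=\cl(Ca_i)$ and $U_1=\cl(Cab)$. By Propositions \ref{amalgam} and \ref{embedding}, we can arrange that the union $U_{i+1}$ of $U_i$ and $\cl(Ca_ia_{i+1})$ is their amalgam over $E_i$ and is closed in $\M$. Note that $e\in\dcl^{eq}(a_i)$ for all $i$.

Take $k>2d(a/C)+1$, and a finite convex $W\subseteq U_k$ containing $a_0a_k$ with
\[
\delta(W)-\delta(W\cap C)=d(a_0a_k/C)\le2d(a/C).
\]
The numbers $\delta(W\cap U_i)$ are nondecreasing and at least $\delta(W\cap C)$, so two consecutive ones are equal. For the corresponding $i$ we have $W\cap U_{i+1}\subseteq U_i$. Hence $W\cap E_{i+1}\subseteq E_i\cap E_{i+1}=C$. Cutting the chain at $E_{i+1}$ writes $W$ as a union of convex sets $W^-\supseteq a_0$ and $W^+\supseteq a_k$ with
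\[
\delta(W)=\delta(W^-)+\delta(W^+)-\delta(W\cap C).
\]
By \eqref{relative}, $a_0\ind_Ca_k$. So $e\in\acl^{eq}(C)$.

Now let $G$ be an infinite group type-definable over a model $A_0$. Take independent generics $g_1,g_2,g_3$ of $G$ (see \cite[Chapter 4]{Wagner}). Let $A_i$ be the real part of $\acl^{eq}(A_0g_i)$, and let $A_{ij}=\cl(A_iA_j)$. By Propositions \ref{amalgam} and \ref{embedding}, we may choose the $g_i$ so that $A_{12}\cup A_{13}\cup A_{23}$ is closed. The product $g=g_1g_2g_3$ is generic over each $A_{ij}$, and so independent from it over $A_0$. A real element algebraic over $g$ lies in some $A_{ij}$, and therefore in $A_0$. By the first assertion $g$ is algebraic over $A_0$, a contradiction.
\end{proof}

\section{Stability of the forking relation in rank three}\label{low}

Let $T$ be any supersimple theory, and work in $T^{eq}$. By \cite{BPW}, $T$ eliminates hyperimaginaries. So the independence theorem, and with it Fact \ref{pairs}, holds over algebraically closed sets. We write $\Cb(a/A)$ for the algebraic closure of the canonical base of $\tp(a/\acl(A))$. We use additivity of finite $\SU$-rank, and the standard fact that $a\ind_AB$ and $a\ind_BA$ together imply $\Cb(a/A)=\Cb(a/B)\subseteq\acl(A)\cap\acl(B)$; see \cite{Wagner}. For a tuple $u$, the notation $u\in\acl(A)$ refers to all its entries.

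\subsection{Reduced pairs and rank two}

Call a dependent pair $a,b$ of finite rank \emph{reduced} if $\Cb(a/b)=\acl(b)$ and $\Cb(b/a)=\acl(a)$. Every dependent pair $a,b$ of finite rank yields a reduced pair of finite tuples $a_0\in\acl(a)$, $b_0\in\acl(b)$: choose them dependent with $\SU(a_0)+\SU(b_0)$ least.

\begin{lemma}\label{drop}
If $a,b$ is reduced, $a\ind_cb$, and $a,b\notin\acl(c)$, then $\SU(a)>\SU(a/b)>\SU(a/c)\ge1$. The same holds with $a$ and $b$ exchanged.
\end{lemma}

\begin{proof}
We have $\SU(a/c)=\SU(a/bc)\le\SU(a/b)$. Equality would give $b\in\Cb(a/b)\subseteq\acl(c)$.
\end{proof}

Recall that in an indiscernible sequence of length $\omega+\omega$, the second half is independent and indiscernible over the algebraic closure of the first half.

\begin{prop}[Brower \cite{Brower}]\label{ranktwo}
If $a\nind b$, where $a,b$ are finite tuples of finite rank and one has rank at most $2$, then the dependence has a stable witness.
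\end{prop}

\begin{proof}
Pass to a reduced pair $a_0,b_0$. Suppose there were infinitely many distinct $u_i$ and distinct $v_j$ with $u_iv_j\equiv a_0b_0$ for all $i,j$. We could take $(u_i,v_i)$ indiscernible of length $\omega+\omega$. Lemma \ref{drop}, applied to $u_\omega,v_{\omega+1}$ over the first half, would make both ranks at least $3$. So by compactness, some $\psi(u,v)\in\tp(a_0b_0)$ omits a finite complete bipartite graph. Strengthen $\psi$ so that $\psi(u,b_0)$ forks. It still omits that graph, so it is stable.

We return to $a,b$ as in \cite{CP}. Take $\alpha(u,x)\in\tp(a_0a)$ and $\beta(v,y)\in\tp(b_0b)$, with uniformly finitely many solutions in $u$ and $v$ respectively, such that $\beta(v,b)$ isolates $\tp(b_0/b)$. Then $\varphi(x,y)=\exists uv\,(\alpha\wedge\beta\wedge\psi)$ is stable by Ramsey's theorem. Every solution of $\varphi(x,b)$ forks with $b$, so this formula forks.
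\end{proof}

\subsection{Recovering projective geometry in rank three}

\begin{prop}\label{rigid}
Let $c$ be algebraically closed and $\SU(a),\SU(b)\le3$. Suppose that $a\equiv_ca'$, $b\equiv_cb'$, $a\ind_cb$ and $a'\ind_cb'$. If $a\nind b$, then $a'\nind b'$.
\end{prop}

The proof imitates the construction of a collineation of projective space with a given center $o$ and axial plane $\pi$. We will see that if $a'\ind b'$, then the center can be recovered from the axis, one point and its image. This is impossible.

\begin{proof}
Suppose $a'\ind b'$. We may assume that $a,b$ is reduced. If $a\in c$ or $b\in c$, then $ab\equiv a'b'$, which is absurd. So by Lemma \ref{drop}, each of $a,b$ has rank $3$, rank $2$ over the other, and rank $1$ over $c$.

Let $a_1,a_2$ be $c$-independent realizations of $\tp(a/c)$. We claim that
\begin{equation}\label{twopoints}
\Cb(b/c)\subseteq\acl(a_1a_2);
\end{equation}
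compare \cite{Peretz}. Choose $b_1\ind_ca_1a_2$ with $a_ib_1\equiv_cab$ for $i=1,2$. If $\SU(b_1/a_1a_2)=2$, then $\acl(a_1)=\Cb(b_1/a_1)=\Cb(b_1/a_2)=\acl(a_2)$, which is false. So $\SU(b_1/a_1a_2)=1=\SU(b_1/ca_1a_2)$, and \eqref{twopoints} follows.

Since $a_1a_2$ is independent from $c$ over $\Cb(a/c)$, we get $\Cb(b/c)\subseteq\Cb(a/c)$. By symmetry the two are equal. Replace $c$ by this set, which preserves the hypotheses. Then
\[
6=\SU(a'b')\le\SU(a'b'c)=\SU(c)+2=\SU(a_1a_2)\le6.
\]
So $\SU(c)=4$, $a_1\ind a_2$, and $c\in\acl(a'b')$. By additivity, $\SU(c/a)=\SU(c/b)=2$ and $\SU(c/ab)=1$.

Replace $a,b$ by enumerations of their algebraic closures, extend $a',b'$ correspondingly, and enumerate $c$. Call conjugates of $a$, $c$, $b$ \emph{points}, \emph{lines} and \emph{planes}, respectively. Call conjugates of $(a,c,b)$ \emph{flags}, and call two objects \emph{incident} if they occur in a flag. The following statements hold, as do their duals, in which points and planes are exchanged.
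\begin{itemize}
\item[(I)] If points $u,u'$ are incident with a line $l$ and $u\ind_lu'$, then $l\in\acl(uu')$ and $u\ind u'$.
\item[(II)] If a point $u$ is incident with lines $l,l'$ and $\acl(l)\ne\acl(l')$, then $u\in\acl(ll')$.
\item[(III)] If a point $u$ is incident with a line $l$ and a plane $z$, and $z\ind l$, then $u\in\acl(lz)$.
\end{itemize}
We have just proved (I). If (II) failed, then $\SU(u/ll')=1$, so $\acl(l)=\Cb(u/l)=\Cb(u/l')=\acl(l')$. If (III) failed, then $u\ind_lz$, and hence $u\ind z$.

\medskip\noindent\emph{Step 1: two flags in perspective.}
Take flags $(p,l,\sigma)$ and $(p,l',\sigma)$ with $l\ind_{p\sigma}l'$, and put $D=\acl(ll')$. By (II), $D$ contains $p$ and $\sigma$, so $\SU(D)=7$. Counting ranks gives $l\ind_\sigma l'$ and $l\ind_pl'$.

By the independence theorem over $\sigma$, there is a line $s\ind_\sigma D$ with $sl\equiv_\sigma sl'\equiv_\sigma l'l$. So there are points $x,x'$ such that $(x,l,\sigma)$, $(x,s,\sigma)$, $(x',l',\sigma)$ and $(x',s,\sigma)$ are flags. By (II), $x\in\acl(ls)$ and $x'\in\acl(l's)$. Hence $x\ind_{s\sigma}x'$, and so $x\ind_sx'$. By (I), $s\in\acl(xx')$. Since $\SU(s/D)=2$, the points $x,x'$ have rank $1$ over $D$ and are independent over $D$.

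Dually, there are a line $t\ind_pD$ and planes $y,y'$ such that $(p,l,y)$, $(p,t,y)$, $(p,l',y')$ and $(p,t,y')$ are flags. Here $t\in\acl(yy')$, and $y,y'$ have rank $1$ over $D$ and are independent over $D$.

Apply Fact \ref{pairs} over $l$ to the three tuples $D,x,y$. It shows that $\tp(x/D)$ and $\tp(y/D)$ have $D$-independent realizations forming a flag with $l$. The same holds for $x',y'$ and $l'$. Now apply Fact \ref{pairs} over $D$. Keeping $\tp(xx's/D)$ and $\tp(yy't/D)$ fixed, we may assume that $x,x',y,y'$ are independent over $D$ and that
\[
(x,l,y)\text{ and }(x',l',y')\text{ are flags.}
\]
Finally, choose a point $o$ such that $(o,s,\sigma)$ is a flag, and then a plane $\pi$ such that $(p,t,\pi)$ is a flag, each of rank $1$ over everything chosen before. The whole configuration has rank $7+4+2=13$, and
\begin{equation}\label{center}
o\notin\acl(\pi xx').
\end{equation}

By (I), $s\in\acl(ox)$ and $t\in\acl(\pi y)\cap\acl(\pi y')$. By (II), $\sigma\in\acl(ls)$, $p\in\acl(lt)$, $x'\in\acl(l's)$ and $y'\in\acl(l't)$. So the whole configuration is algebraic over $o\pi xlyl'$. Now $\SU(o\pi xly)\le3+3+6$ and $\SU(l'/p\sigma)=1$. It follows that $o$, $\pi$ and $xly$ are independent, and that $\SU(l'/o\pi xly)=1$.

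By (III), $p\in\acl(\pi l)$ and $\sigma\in\acl(ol)$. By (I), $l'\in\acl(px')\cap\acl(\sigma y')$ and $x'\ind p$. Since $t\ind_pD$ and $t\ind_Dx'$, we get $t\ind x'$. So (III) also gives $y'\in\acl(tx')$. In summary,
\begin{equation}\label{relations}
l'\in\acl(\pi lx')\cap\acl(oly'),\qquad x'\in\acl(oxl'),\qquad y'\in\acl(\pi yl')\cap\acl(\pi yx').
\end{equation}

\medskip\noindent\emph{Step 2: the collineation.}
Put $e=\acl(o\pi)$, and let
\[
X=\acl(exx'),\qquad H=\acl(ell'),\qquad Y=\acl(eyy').
\]
By \eqref{relations}, $x',l',y'$ are interalgebraic over $exly$, so each has rank $1$ over that set. Since $s\in\acl(ex)$, $t\in\acl(ey)$ and $p,\sigma\in\acl(el)$, we also have $\SU(x'/ex)=\SU(y'/ey)=\SU(l'/el)=1$. Using \eqref{relations} again, the ranks over $e$ are
\[
\begin{array}{ccccccc}
X&Y&H&XY&XH&YH&XYH\\ \hline 4&4&5&6&6&6&7.
\end{array}
\]

Let $X_1=X$, and let $X_2$ be an independent copy of it over $HY$. Write $x_i$ for the copy of $x$ in $X_i$. As $X\subseteq\acl(Hx)$, we have $\SU(x/HY)=1$, so $x_1\ind_lx_2$. By (I) and \eqref{relations}, $H\subseteq\acl(X_1X_2)$. Therefore $\SU(X_1X_2/e)=7$ and $\SU(X_1X_2/Y)=4$. Thus $X_1\ind_YX_2$, and also $X_1\ind_HX_2$.

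Choose $X_3\ind_YX_1X_2$ with $X_1X_3\equiv_YX_2X_3\equiv_YX_1X_2$. There is then a line $l_1\in\acl(x_1x_3)$ incident with $x_3$ and $y$. Since $\SU(x_3/l)\ge\SU(x/Y)=2$, we have $\acl(l_1)\neq\acl(l)$. By (II) and \eqref{relations}, $Y\subseteq\acl(X_1X_2X_3)$. Hence $\SU(X_1X_2X_3/e)=4+6=10$, and
\[
\SU(X_3/X_1X_2)=\SU(X_3/X_1)=\SU(X_3/X_2)=3.
\]
So $h=X_1\cap X_2$ contains $\Cb(X_3/X_1X_2)$. As $\SU(X_3/e)=4$, the set $h$ is strictly larger than $e$. As $\SU(X_1X_2/e)=7$, we have $\SU(h/e)=1$. The independence of $X_1$ and $X_2$ over $Y$ and over $H$ gives $h\subseteq X\cap Y\cap H$.

Suppose $h\subseteq\acl(exly)$. Since $X\ind_{ex}ly$ and $Y\ind_{ey}xl$, this gives $h\subseteq\acl(ex)\cap\acl(ey)$. Then $\SU(x/h)=2=\SU(x/ey)$, so $y\in\Cb(x/y)=\Cb(x/ey)\subseteq h\subseteq\acl(ex)$. This is false. Therefore $h\ind xly$, and comparing ranks gives
\[
X=\acl(hx),\qquad H=\acl(hl),\qquad Y=\acl(hy).
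\]

\medskip\noindent\emph{Step 3: the action on planes determines the center.}
Let $k=\Cb(yy'/h)$, so that $y'\in\acl(ky)$. We show that $o\in k$.

Take two $H$-independent realizations $y_1y_1'$ and $y_2y_2'$ of $\tp(yy'/H)$. We have $\SU(y/H)=1$ and $y\in\acl(lt)\subseteq\acl(Hy')$. Hence $y_1'\ind_{l'}y_2'$, and by (I), $l'\in\acl(y_1'y_2')\subseteq\acl(ky_1y_2)$. Since $y_1y_2\ind_lH$, it follows that $l'\in\acl(kl)$. So $\sigma\in\acl(kl)$. We also know that $\sigma\in\acl(ol)$. As $l\ind h$, we get $\sigma\ind_kh$ and $\sigma\ind_oh$. The pair $o,\sigma$ is reduced, so $o\in\Cb(\sigma/o)=\Cb(\sigma/h)\subseteq k$.

\medskip\noindent\emph{Step 4: the contradiction.}
Both $x$ and $y$ are independent from $H$ over $l$. By Fact \ref{pairs} over $l$, there are $u\equiv_Hx$ and $v\equiv_Hy$ with $uv\ind_lH$ and $ulv\equiv a'cb'$. Choose $u',v'$ with $uu'\equiv_Hxx'$ and $vv'\equiv_Hyy'$.

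Now $u\ind v$ and $h\ind ulv$, so $u\ind_hv$. Hence $uu'\ind_hvv'$ and $\SU(vv'/huu')=3$. On the other hand $l\in\acl(uv)$, and \eqref{relations} gives $l'\in\acl(\pi lu')$ and $v'\in\acl(\pi vl')$. So $v'\in\acl(\pi uu'v)$, and $\SU(vv'/\pi uu')\le3$. Thus $vv'\ind_{\pi uu'}h$ as well, and
\[
o\in k=\Cb(vv'/h)\subseteq\acl(\pi uu').
\]
Since $uu'\equiv_Hxx'$, this contradicts \eqref{center}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Suppose $(a_i,b_i)$ is indiscernible, the $a_i$ and $b_i$ have rank at most $3$, and $a_i\nind b_j$ exactly when $i<j$. Extend the sequence to length $\omega+\omega$, and let $c$ be the algebraic closure of the first half. Then $a=a'=a_{\omega+1}$, $b=b_{\omega+2}$ and $b'=b_\omega$ contradict Proposition \ref{rigid}.

Now let $T$ be countably categorical, and let $a\nind b$ be finite tuples of rank at most $3$. The conditions $x\equiv a$, $y\equiv b$ and $x\nind y$ are expressed by a single formula. It is stable by the first part, so it is a stable witness.
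\end{proof}

Theorem \ref{main} and Proposition \ref{ranktwo} decide the stable forking conjecture over a named base for every pair of finite ranks in supersimple theories. For stability of the forking relation, and for countably categorical theories, Theorems \ref{three} and \ref{four} leave exactly two pairs undecided, up to symmetry.

\begin{question}
In a supersimple theory, is the forking relation always stable between a type of rank $3$ and a type of rank $4$ or $5$?
\end{question}

\end{document}
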